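\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{H}
\newcommand{\ot}{\otimes}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\inv}{^{\mathrm{inv}}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\YD}{{}^K_K\mathcal{YD}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Finite generation in braided categories]
{Finite generation in braided tensor categories and cohomology of braided Hopf algebras}
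\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hilbert's basis theorem in every finite braided tensor category:
a finitely generated commutative algebra is Noetherian. We also prove Noether's
finiteness theorem: in positive characteristic, such an algebra is a finite module over
its invariants, which are finitely generated. In characteristic 0 the second
theorem holds exactly when the category is semisimple.

These results apply to the cohomology of a braided Hopf algebra over any finite
dimensional Hopf algebra. We show that finite generation of cohomology passes to
Radford biproducts with any semisimple Hopf algebra, and, in positive characteristic and
under a condition on weights, with any Hopf algebra whose own cohomology is finitely generated.
For a connected graded braided Hopf algebra we show that each linear strand of the cohomology is
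Noetherian. This gives polynomial stability for the homology of braid groups with
coefficients in tensor powers of any finite dimensional Yetter-Drinfeld module.
\end{abstract}

\maketitle

\section{Introduction}

Etingof and Ostrik \cite{EO} conjectured that every finite tensor category has finitely
generated cohomology. The models for this conjecture are the theorem of Golod, Venkov and
Evens \cite{Go,Ve,Ev} for finite groups and that of Friedlander and Suslin \cite{FS} for
finite group schemes; see \cite{Be} for a recent discussion. Mastnak, Pevtsova, Schauenburg
and Witherspoon \cite{MPSW} proved it for a large class of pointed Hopf algebras. Along the way
they showed that the cohomology of a Hopf algebra in a braided category is braided graded
commutative. For an ordinary Hopf algebra, commutativity of cohomology is useful because it gives
access to two classical theorems. Hilbert's basis theorem turns finite generation into the
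Noetherian property, and Noether's theorem allows one to pass to invariants. Neither theorem
has been available for braided commutative algebras in general.

This has limited the known results on Radford biproducts $R\# K$, where $K$ is a finite dimensional
Hopf algebra and $R$ is a Hopf algebra in the category $\YD$ of Yetter-Drinfeld modules.
Finitely generated commutative algebras in $\YD$ are known to be Noetherian when $K$ is a group
algebra \cite{AAPW} or the dual of one \cite{AN}. Andruskiewitsch, Jaklitsch, Nguyen, Oswald,
Plavnik, Shepler and Wang \cite[\S2.4]{AJ} ask whether this is so for semisimple $K$. They
identify it as the missing step in proving that $R\# K$ inherits finitely generated cohomology from $R$.
For {\em symmetric} tensor categories, Venkatesh \cite{Vk} proved both theorems
in the presence of a fiber functor to the Verlinde category, and the subject has been developed
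further in \cite{CEO,Co}. Integrality over the invariants of a Hopf algebra action was studied by
Cohen, Westreich and Zhu \cite{CWZ,Z} and by Skryabin \cite{Sk}, who proved it in positive characteristic for
algebras that are commutative in the usual sense. See \cite{Sk2} for extensions, due to Eryashkin and Skryabin,
to algebras with a polynomial identity.

In this paper we prove both theorems in an arbitrary finite braided tensor category $\B$.
Every finitely generated commutative algebra $A$ is Noetherian, in any characteristic
(Theorem \ref{hilbert}). If the characteristic is positive or $\B$ is semisimple, then the invariants
of $A$ are finitely generated and $A$ is finite over them. In every remaining category this
fails for some $A$ (Theorem \ref{noether}). The proofs use no fiber functor and no classification.

We give three applications to cohomology. First, for any connected graded Hopf algebra in $\YD$
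with finite dimensional components, such as a Nichols algebra, the diagonal part of the cohomology ring
is Noetherian and each linear strand is a finite module over it (Theorem \ref{strands}). This extends
the polynomial stability of Hurwitz spaces, due to Bianchi and Miller \cite{BM} following
Ellenberg, Venkatesh and Westerland \cite{EVW}, from finite groups to all finite dimensional Hopf algebras.
Second, in positive characteristic a finite tensor category with finitely generated cohomology
also has finitely generated cohomology with coefficients in any finitely generated commutative algebra
in its center (Theorem \ref{cfg}). This is the form of finite generation that Touz\'e and van der Kallen \cite{TK}
proved for reductive groups. Third, we answer the question of \cite{AJ} and prove that finite generation
passes from $R$ to $R\# K$ for every semisimple $K$. In positive characteristic we prove the same for
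every $K$ with finitely generated cohomology, provided $R$ satisfies a condition on weights that
holds, for instance, for Koszul algebras (Theorem \ref{biproduct}). The earlier results of this
kind \cite{Ne,AJ} need a smooth deformation of $R$, and need $K$ to be semisimple, cocommutative, or
smoothly deformable itself.

We do not prove the conjecture of Etingof and Ostrik. Nor do we fully answer
\cite[Question 1.1]{AJ}, which asks whether $R\# K$ has finitely generated cohomology whenever $R$ and
$K$ do. For general $R$ and $K$ in positive characteristic, we show that the second page of the relevant spectral
sequence is Noetherian, but not that the sequence stops at a finite page.

Our proof attaches to $A$ an ordinary ring $\Lambda(A)$ with the same modules. In Section \ref{sec-pi}
we show, by a counting argument in the manner of Regev \cite{Re}, that $\Lambda(A)$ satisfies a polynomial
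identity. In Section \ref{sec-prime} we use this to embed a prime algebra $A$ in a simple algebra of finite length
over a large field. The simple algebra is self-injective by a theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ}.
We deduce that the determinants of all elements of $\Lambda(A)$ have a common denominator, and this
produces invariants. That section adapts Martindale's extended centroid \cite{Ma} and the trace rings of
PI theory \cite[Ch.\ 13]{MR}, although $\Lambda(A)$ need not be semiprime. The two finiteness theorems follow by
induction in Section \ref{sec-main}. Sections \ref{sec-strands} and \ref{sec-biproducts} contain the applications.

\section{Definitions and Preliminary Results}\label{sec-prelim}

Let $k$ be an algebraically closed field. Let $\B$ be a finite braided tensor category over $k$ in the sense of
\cite{EGNO}, with unit object $\one$ and braiding $c$. We suppress associativity constraints.

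\subsection*{Commutative algebras}
As an abelian category, $\B$ is the category of finite dimensional modules over a finite dimensional algebra.
We work in its ind-completion, which is the category of all modules over that algebra.
Thus ``object'' means ind-object, and the objects of $\B$ itself are called {\em finite}. The tensor product is exact,
and a tensor product of nonzero objects is nonzero. If $\K$ is an algebraically closed extension of $k$, extension of
scalars gives a finite braided tensor category $\B_\K$ over $\K$. Its ind-objects are
the ind-objects of $\B$ equipped with an action of $\K$.

An algebra $A$ with multiplication $m$ is {\em commutative} if $mc_{A,A}=m$. Modules are left modules.
If $X$ is a subobject of $A$ and $Y$ is a subobject of an $A$-module $N$, write $XY$ for the image of $X\ot Y$ in $N$.
In a commutative algebra $XY=YX$ for all subobjects $X,Y$, so left ideals are two-sided.
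We call $A$ {\em prime} if $A\neq 0$ and the product of two nonzero ideals is nonzero, and
{\em simple} if it has exactly two ideals.

The algebra $A$ is {\em finitely generated} if it is a quotient of the tensor algebra $T(X)$ of a finite object $X$.
If $A$ is also commutative, it is a quotient of $\Sym(X)$, the graded commutative quotient of $T(X)$ by the ideal
generated by the image of $c_{X,X}-1$. (No signs are involved here.) A module is finitely generated if it is a quotient of $A\ot Y$ with $Y$ finite.
We call $A$ {\em Noetherian} if every finitely generated module satisfies the ascending chain condition on submodules.

The {\em invariants} of a commutative algebra $A$ form the commutative $k$-algebra $A\inv=\Hom(\one,A)$.
It acts on every $A$-module by module endomorphisms. An object $N$ on which a commutative $k$-algebra $S$ acts is
{\em finite over $S$} if $N=SX$ for some finite subobject $X$.

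Cohomology algebras are {\em braided graded commutative}: they are commutative once the braiding is multiplied by
the usual sign. If the characteristic is not 2, such an algebra is a commutative algebra in the finite braided tensor
category $\B\boxtimes\mathrm{sVec}$. So all our results apply to them.

\subsection*{The ring $\Lambda(A)$}
Fix a projective generator $P$ of $\B$ and put $W=P\ot P^*$. This is a projective object. It is also an algebra, whose
multiplication $m_W$ is given by evaluation and whose unit is the coevaluation $\one\to W$. For any object $X$ let
$$
  \Lambda(X)=\Hom(P,X\ot P)\simeq\Hom(\one,X\ot W).
$$
The functor $\Lambda$ is exact and faithful and commutes with direct sums. Therefore $X$ is finite if and only if $\Lambda(X)$
is finite dimensional, and $X$ is finite over $S$ if and only if $\Lambda(X)$ is a finitely generated $S$-module.

If $A$ is an algebra, then $\Lambda(A)$ is a $k$-algebra with product $rs=(m\ot 1_P)(1_A\ot s)r$.
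It is opposite to the endomorphism ring of $A\ot P$, a finitely generated projective generator for $A$-modules. Hence
$N\mapsto\Hom(P,N)$ is an equivalence from $A$-modules to left $\Lambda(A)$-modules. In particular $A$ is Noetherian if
and only if $\Lambda(A)$ is left Noetherian. If $A$ is commutative, $A\inv$ is a central subalgebra of $\Lambda(A)$.

For subobjects $X,Y\subset A$ and $Z\subset N$ we have
\begin{equation}\label{products}
  \Lambda(X)\Hom(P,Z)=\Hom(P,XZ),\qquad \Lambda(X)\Lambda(Y)=\Lambda(XY).
\end{equation}
For the first equality, write $Z$ as a quotient of a sum of copies of $P$. Then $XZ$ is a quotient of a sum of
copies of $X\ot P$, and every morphism $P\to XZ$ lifts to this sum. The second equality is the case $Z=Y\ot P$.
It follows that if $X$ generates $A$, then $\Lambda(\one)$ and $\Lambda(X)$ generate $\Lambda(A)$.

\subsection*{Simple algebras and polynomial identities}
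It is proved in \cite{CSZ} that an algebra in a finite tensor category has no nonzero nilpotent ideal
if and only if it is a product of simple algebras, if and only if its category of modules is an exact module category.
In an exact module category, projective objects are injective \cite{EO}, \cite[\S7.6]{EGNO}. We use the following consequence.

\begin{thm}\label{csz}
Let $A$ be a finite prime commutative algebra in $\B$. Then $A$ is simple, and $A\ot Y$ is an injective $A$-module for
every finite projective object $Y$.
\end{thm}

We also use three standard facts about a finitely generated $k$-algebra $\Lambda$ that satisfies a polynomial identity;
see \cite{Ro,Br} and \cite[Ch.\ 13]{MR}.
\begin{enumerate}
\item[(P1)] Some finite product of prime ideals of $\Lambda$ is zero. Indeed there are finitely many minimal primes
(Procesi), and their intersection is nilpotent (Razmyslov, Kemer, Braun).
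\item[(P2)] Every prime ideal is the kernel of a homomorphism $\Lambda\to M_d(\K)$ whose image spans $M_d(\K)$ over $\K$,
for some $d$ and some algebraically closed field $\K\supset k$ (Posner).
\item[(P3)] There are finitely many elements $w_1,\dots,w_h\in\Lambda$, not necessarily distinct, such that
the products $w_1^{a_1}\cdots w_h^{a_h}$ with $a_i\geq 0$ span $\Lambda$ (Shirshov).
\end{enumerate}

\subsection*{A finite generation lemma}
In Section \ref{sec-biproducts} we need the following form of \cite[Lemma 1.6]{FS} and \cite[Lemma 2.5]{MPSW}.

\begin{lemma}\label{ss}
Let $E$ be a multiplicative spectral sequence converging to a graded algebra $H$, and let $\wt E$ be a spectral sequence
of $E$-modules converging to an $H$-module $\wt H$. Assume that the filtrations are finite in each degree. Suppose that
for some $r$, both $E_r$ and $\wt E_r$ are finite modules over a finitely generated commutative bigraded subalgebra of $E_r$
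that consists of permanent cycles of even total degree. Then $H$ is a finitely generated algebra and $\wt H$ is a finitely
generated $H$-module.
\end{lemma}

\section{A polynomial identity}\label{sec-pi}

For morphisms $r\colon\one\to X\ot U$ and $s\colon\one\to Y\ot V$, define
$$
  r\boxtimes s=(1_X\ot c_{U,Y}\ot 1_V)(r\ot s)\colon\ \one\longrightarrow (X\ot Y)\ot(U\ot V).
$$
This operation is natural in $X,Y,U,V$, and it is associative by the hexagon axioms.

\begin{lemma}\label{swap}
We have
$$
  (1_{X\ot Y}\ot c_{U,V})(r\boxtimes s)=(1_X\ot s\ot 1_U)r=(c_{Y,X}\ot 1_{V\ot U})(s\boxtimes r).
$$
\end{lemma}

\begin{proof}
By the hexagon axioms, the left side is $(1_X\ot c_{U,Y\ot V})(r\ot s)$ and the right side is
$(c_{Y\ot V,X}\ot 1_U)(s\ot r)$. Each equals the middle term, by naturality of the braiding with respect to $s$.
\end{proof}

\begin{thm}\label{pi}
If $A$ is commutative, then $\Lambda(A)$ satisfies a polynomial identity.
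\end{thm}

\begin{proof}
View elements of $\Lambda(A)$ as morphisms $\one\to A\ot W$. The product is then
$rs=(m\ot m_W)(1_A\ot s\ot 1_W)r$. By Lemma \ref{swap} this equals $(m\ot m_Wc_{W,W})(r\boxtimes s)$.
So there is a morphism $\mu\colon W^{\ot n}\to W$ such that
$$
  r_1\cdots r_n=(m^{(n)}\ot\mu)(r_1\boxtimes\cdots\boxtimes r_n)
$$
for all $r_i\in\Lambda(A)$, where $m^{(n)}\colon A^{\ot n}\to A$ is the iterated multiplication.

By Lemma \ref{swap}, interchanging two adjacent factors of $r_1\boxtimes\cdots\boxtimes r_n$ has the effect of
applying $c^{-1}$ to the corresponding two copies of $A$ and $c$ to the corresponding two copies of $W$. Since $A$ is commutative,
the first of these operations does not change $m^{(n)}$. Hence for each permutation $\sigma$ there is a morphism
$\mu_\sigma\colon W^{\ot n}\to W$, independent of the $r_i$, with
$$
  r_{\sigma(1)}\cdots r_{\sigma(n)}=(m^{(n)}\ot\mu_\sigma)(r_1\boxtimes\cdots\boxtimes r_n).
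$$

Let $\ell$ be the largest length of $W\ot L$ with $L$ simple. Then $W^{\ot n}$ has length at most $\ell^n$, and so
$\dim\Hom(W^{\ot n},W)\leq\ell^{n+1}$. For large $n$ this is less than $n!$. There is then a nontrivial relation
$\sum a_\sigma\mu_\sigma=0$ with $a_\sigma\in k$, and $\sum a_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}$ is an identity of $\Lambda(A)$.
\end{proof}

\section{Prime algebras}\label{sec-prime}

Throughout this section $A$ is a finitely generated prime commutative algebra. By Theorem \ref{pi},
the facts (P1)--(P3) apply to $\Lambda(A)$.

\begin{lemma}\label{generic}
There are an algebraically closed field $\K\supset k$ and a finite simple commutative algebra $\ol A$ in $\B_\K$
such that $A$ is a subalgebra of $\ol A$ and $\K A=\ol A$.
\end{lemma}

\begin{proof}
Choose prime ideals $\mathfrak p_1,\dots,\mathfrak p_s$ of $\Lambda(A)$ with product zero. Let $I_j$ be the largest
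ideal of $A$ with $\Lambda(I_j)\subset\mathfrak p_j$. By (\ref{products}), $I_1\cdots I_s=0$. So $I_j=0$ for some $j$.

By (P2) applied to $\mathfrak p_j$, the algebra $\Lambda(A)\ot_k\K$ has a simple module of finite dimension over $\K$ whose
annihilator in $\Lambda(A)$ is $\mathfrak p_j$. It corresponds to a simple module $N$ over $A\ot_k\K$ that is a finite
object of $\B_\K$. Let $\ol A$ be the quotient of $A\ot_k\K$ by the annihilator of $N$. It is a finite object of $\B_\K$, since it embeds in
$N\ot N^*$. It is prime, since $JN=N$ for each of its nonzero ideals $J$. So it is simple by Theorem \ref{csz}.
The kernel of $A\to\ol A$ annihilates $N$, so by (\ref{products}) it is contained in $I_j=0$.
\end{proof}

Thus $\ol A$ is a simple module over itself, and its endomorphism ring is $\K$. If $I$ is a nonzero ideal of $A$, then
$\K I=\ol A$. In particular $I$ annihilates no nonzero subobject of an $\ol A$-module. Define
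$$
  F=\{f\in\K\mid fI\subset A\text{ for some nonzero ideal }I\text{ of }A\},\qquad Q=FA\subset\ol A .
$$
Since $A$ is prime, $F$ is a subring of $\K$. It is a field: if $f\neq 0$ and $fI\subset A$, then $fI$ is a nonzero ideal
and $f^{-1}(fI)\subset A$. For any object $Y$, a finite subobject $Z$ of $Q\ot Y$ lies in a finite sum $\sum f_i(A\ot Y)$ with $f_i\in F$.
Therefore
\begin{equation}\label{clear}
  IZ\subset A\ot Y\quad\text{for some nonzero ideal }I\text{ of }A.
\end{equation}

\begin{lemma}\label{centroid}
{\rm (a)} If $I$ is a nonzero ideal of $A$, every $A$-linear morphism $g\colon I\to A$ is multiplication by an element of $F$.

{\rm (b)} The natural morphism $Q\ot_F\K\to\ol A$ is an isomorphism.
\end{lemma}

\begin{proof}
(a) Let $\iota\colon I\to A$ be the inclusion. On $I\ot I$ we have
$$
  m(g\ot\iota)=m(\iota\ot g)c=gmc=gm=m(\iota\ot g).
$$
Extend $g$ and $\iota$ to $\K$-linear morphisms $\ol g,\ol\iota\colon I\ot_k\K\to\ol A$. The morphism $\ol\iota$ is onto.
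The displayed identity gives $\ol g(\ker\ol\iota)\,\ol A=0$, so $\ol g$ vanishes on $\ker\ol\iota$. It therefore induces an endomorphism of the
$\ol A$-module $\ol A$, which is a scalar $f\in\K$. Since $fI=g(I)\subset A$, we have $f\in F$.

(b) The morphism is onto. Suppose its kernel $N$ is nonzero. Choose a basis of $\K$ over $F$, so that $Q\ot_F\K$ is a direct
sum of copies $Q\ot b$ of $Q$. Apply (\ref{clear}) to a nonzero finite subobject of $N$. We find basis elements
$b_1,\dots,b_s$ such that the $A$-module $N'=N\cap\bigoplus_i A\ot b_i$ is nonzero. Take $s$ minimal. Then the first projection maps
$N'$ isomorphically onto a nonzero ideal $I$. By (a), the $i$th projection is $f_i$ times the first, for some $f_i\in F$ with $f_1=1$.
The image of $N'$ in $\ol A$ is then $(\sum f_ib_i)I$. This is nonzero, a contradiction.
\end{proof}

By (b), $\Lambda(Q)\ot_F\K\simeq\Lambda(\ol A)$. So $\Lambda(Q)=F\Lambda(A)$ is an $F$-algebra of finite dimension $n$.
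Choose an $F$-basis $e_1,\dots,e_n$ of it contained in $\Lambda(A)$, and write $r=\sum f_i(r)e_i$ for $r\in\Lambda(Q)$.
The next lemma says that the coordinates of all elements of $\Lambda(A)$ have a common denominator.

\begin{lemma}\label{denominator}
There is a nonzero ideal $I$ of $A$ such that $f_i(r)I\subset A$ for all $r\in\Lambda(A)$ and all $i$.
\end{lemma}

\begin{proof}
Regard elements of $\Lambda(\ol A)$ as $\ol A$-linear morphisms $\ol A\to\ol A\ot W$. Let $u$ be the identity element of this ring,
that is, the morphism given by the unit of $W$. The $e_j$ are linearly independent over $\K$, and $\ol A$ is a simple module with endomorphism
ring $\K$. So together they define a monomorphism $\ol A^{\oplus n}\to\ol A\ot W$. By Theorem \ref{csz}, $\ol A\ot W$ is injective.
Hence it has endomorphisms $\phi_1,\dots,\phi_n$ such that
$$
  \phi_i\circ e_j=\delta_{ij}u .
$$
By Lemma \ref{centroid}(b), $\End_{\ol A}(\ol A\ot W)=\Hom(W,Q\ot W)\ot_F\K$. The displayed conditions are linear equations defined
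over $F$, so we may take $\phi_i\in\Hom(W,Q\ot W)$. By (\ref{clear}) there is a nonzero ideal $I$ with $I\phi_i(W)\subset A\ot W$
for all $i$. Equivalently, $\phi_i(I\ot W)\subset A\ot W$.

Now let $r\in\Lambda(A)$. Then $r$ maps $I$ into $I\ot W$. So $\phi_i\circ r=f_i(r)u$ maps $I$ into $A\ot W$. This says that the composite
$$
  f_i(r)I\longrightarrow Q/A\longrightarrow (Q/A)\ot W
$$
is zero. The second arrow is a monomorphism, since $\one\to W$ is one. Therefore $f_i(r)I\subset A$.
\end{proof}

\begin{thm}\label{prime}
Let $A$ be a finitely generated prime commutative algebra.

{\rm (a)} Every nonzero ideal of $A$ contains a nonzero invariant.

{\rm (b)} There is a finitely generated $k$-subalgebra $S\subset F$ such that the algebra $\wt A=SA$ is finite over $S$, and $A$
contains a nonzero ideal of $\wt A$.
\end{thm}

\begin{proof}
For $r\in\Lambda(Q)$, let $\det(r)\in F$ be the determinant of left multiplication by $r$ on $\Lambda(Q)$. Let $S'$ be the
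$k$-linear span of the elements $\det(r)$ with $r\in\Lambda(A)$. Since the determinant is multiplicative, $S'$ is a $k$-subalgebra of $F$.
It contains $\det(\lambda-r)$ for all $\lambda$ in the infinite field $k$. By interpolation it contains all coefficients of the
characteristic polynomial of each $r\in\Lambda(A)$.

The matrix entries of left multiplication by $r\in\Lambda(A)$ are the coordinates $f_i(re_j)$, and $re_j\in\Lambda(A)$. With $I$ as in
Lemma \ref{denominator}, it follows that $\det(r)I^n\subset A$. Hence
\begin{equation}\label{conductor}
  S'I^n\subset A .
\end{equation}

(a) Let $J$ be a nonzero ideal and put $J'=JI^n$. Then $J'\neq 0$, and $S'J'\subset J$ by (\ref{conductor}). Since $\K J'=\ol A$, the
$k$-vector space $\Lambda(J')$ contains an $F$-basis of $\Lambda(Q)$. As $k$ is infinite, it contains an element $r$ with
$z=\det(r)\neq 0$. By the Cayley-Hamilton theorem,
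$$
  zu\in\sum_{j\geq 1}S'r^j\subset\Lambda(S'J')\subset\Lambda(J).
$$
So the composite of $z\colon\one\to Q$ with $Q\to Q/J$ becomes zero after tensoring with $P$, and hence is zero.
Thus $z\in\Hom(\one,J)$.

(b) Take $w_1,\dots,w_h\in\Lambda(A)$ as in (P3). Let $S\subset S'$ be generated by the coefficients of their characteristic
polynomials. Then $\Lambda(\wt A)=S\Lambda(A)$ is spanned over $S$ by the products $w_1^{a_1}\cdots w_h^{a_h}$ with all $a_i<n$.
By (\ref{conductor}), the nonzero ideal $SI^n$ of $\wt A$ is contained in $A$.
\end{proof}

\section{The theorems of Hilbert and Noether}\label{sec-main}

We begin with a version of Lewin's observation \cite{Le} that Noetherian graded algebras are finitely presented.
Let $X$ be a finite object, placed in degree 1.

\begin{lemma}\label{presented}
If $J$ is a proper graded ideal of $T(X)$ and $D=T(X)/J$ is Noetherian, then $J$ is generated as a two-sided ideal by a finite subobject.
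\end{lemma}

\begin{proof}
Write $T=T(X)$. Its augmentation ideal is $T\ot X$, so $J/JX$ is a submodule of $(T\ot X)/JX=D\ot X$. It is therefore finitely generated,
and $J=TY+JX$ for some finite $Y\subset J$. By iteration $J=TYT+JX^a$ for all $a$. Taking $Y$ graded and comparing degrees gives $J=TYT$.
\end{proof}

\begin{thm}\label{hilbert}
Every finitely generated commutative algebra in a finite braided tensor category is Noetherian.
\end{thm}

\begin{proof}
It suffices to treat $\Sym(X)$. Suppose it is not Noetherian. Consider its graded ideals with non-Noetherian quotient. The union of a chain
of such ideals is another one: otherwise it would be finitely generated by Lemma \ref{presented}, and so equal to a member of the chain.
By Zorn's lemma, $\Sym(X)$ has a graded quotient $A$ that is not Noetherian, but whose proper graded quotients all are.
By Lemma \ref{presented}, every graded ideal of $A$ is finitely generated as a two-sided ideal. By commutativity, it is also finitely generated as a module.

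We claim that $A$ is prime. Suppose $IJ=0$ for nonzero ideals $I,J$. Passing to their ideals of leading terms, we may assume they are graded.
For finite $Y$, the object $J\ot Y$ is a finitely generated $A/I$-module, and $(A/J)\ot Y$ is a finitely generated $A/J$-module.
Both satisfy the ascending chain condition. Hence so does $A\ot Y$, a contradiction.

The positive degree part of $A$ is nonzero, since $\one$ is Noetherian. By Theorem \ref{prime}(a) it contains a nonzero invariant $z$,
which we may take to be homogeneous. Then $z$ is a central element of positive degree in the $\N$-graded ring $\Lambda(A)$, and
$\Lambda(A)/z\Lambda(A)=\Lambda(A/zA)$ is left Noetherian. The associated graded ring for the $z$-adic filtration is a quotient of
$\Lambda(A/zA)[t]$, so it is left Noetherian. This filtration is finite in each degree, so all graded left ideals of $\Lambda(A)$ are finitely generated.
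Taking leading terms shows the same for all left ideals. Thus $A$ is Noetherian, a contradiction.
\end{proof}

\begin{cor}\label{plain}
Let $K$ be a finite dimensional Hopf algebra. A finitely generated algebra $A$ in $\YD$ that is commutative, or braided graded commutative,
is left and right Noetherian as an ordinary ring.
\end{cor}

\begin{proof}
The category in which $A$ is commutative is that of modules over a finite dimensional Hopf algebra $D$. This is the Drinfeld double of $K$,
tensored with the group algebra of $\mathbb Z/2$ if there are signs. Theorem \ref{hilbert} says that $A\# D$ is left Noetherian. It is free as a right $A$-module,
so $A$ is left Noetherian. For the other side, apply this to the category with reversed tensor product.
\end{proof}

This answers the question in \cite[\S2.4]{AJ}, and shows that the semisimplicity assumed there is not needed.

\begin{cor}\label{series}
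Let $A$ be a finitely generated commutative $\N$-graded algebra with $A_0=\one$, and let $N$ be a finitely generated graded $A$-module.
Then the length of $N_n$ is a quasi-polynomial in $n$ for large $n$.
\end{cor}

\begin{proof}
By Theorem \ref{hilbert} we may assume the statement for all proper graded quotients of $A$. If $IJ=0$ for nonzero graded ideals $I,J$, apply it to
$JN$ and $N/JN$. Otherwise $A$ is prime. The case $A=\one$ is clear. In the remaining case $A$ has a nonzero homogeneous invariant $z$ of degree $d>0$.
The kernel and cokernel of $z$ on $N$ are finitely generated $A/zA$-modules. So the difference of the lengths of $N_{n+d}$ and $N_n$ is eventually
a quasi-polynomial, and the statement follows.
\end{proof}

Say that a commutative algebra $A$ has {\em property} (N) if it is finite over a finitely generated subalgebra of $A\inv$. Then $A\inv$ is a finite module
over that subalgebra, so it is itself finitely generated. In the next three lemmas we assume that $k$ has characteristic $p>0$.

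\begin{lemma}\label{squarezero}
Let $I$ be an ideal of a commutative algebra $A$ with $I^2=0$. For each $z\in(A/I)\inv$, the element $z^p$ lifts to $A\inv$.
\end{lemma}

\begin{proof}
Pulling back $A\to A/I$ along $z$ gives an extension $0\to I\to X\to\one\to 0$. Let $\delta\in\Ext^1(\one,I)$ be its class. Let $E$ be the quotient of $X^{\ot p}$ by
the sum of the subobjects with two tensor factors equal to $I$. It is an extension of $\one$ by $I^{\oplus p}$. Its class is $(\delta,\dots,\delta)$,
as one sees by applying $X\to\one$ in all factors but one. Multiplication gives a morphism $E\to A$. It induces $z^p\colon\one\to A/I$ on the quotient, and
multiplication by $z^{p-1}$ on each of the $p$ copies of $I$. So the obstruction to lifting $z^p$ is $pz^{p-1}\delta=0$.
\end{proof}

\begin{lemma}\label{lift}
Let $A$ have property {\rm (N)} and let $I$ be any ideal. Then each element of $(A/I)\inv$ has a power that lifts to $A\inv$.
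\end{lemma}

\begin{proof}
Put $S=A\inv$ and let $\mathfrak m$ be a maximal ideal of $S$. We first show that at most one maximal ideal of $A$ contains $\mathfrak mA$.
The algebra $A/\mathfrak mA$ is finite. So some product of its prime ideals is zero, and these are maximal by Theorem \ref{csz}. Hence only finitely many
maximal ideals $M_1,\dots,M_s$ of $A$ contain $\mathfrak mA$, and $(M_1\cdots M_s)^a\subset\mathfrak mA$ for some $a$. The Chinese remainder theorem gives
$$
  A/\mathfrak m^jA\simeq\prod_{i=1}^sA/(M_i^{aj}+\mathfrak m^jA),
$$
compatibly for all $j$. If $s>1$, this yields a nontrivial idempotent in the ring $\varprojlim_j(A/\mathfrak m^jA)\inv$.
Let $\widehat S$ be the completion of $S$ at $\mathfrak m$. Since $A$ is finite over $S$ and $\widehat S$ is flat over $S$, this ring is
$\Hom(\one,A\ot_S\widehat S)=\widehat S$. It is local, so $s\leq 1$.

Now $\ol S=(A/I)\inv$ is a finite $S$-algebra. Suppose distinct maximal ideals $\mathfrak n_1,\mathfrak n_2$ of $\ol S$ lie over $\mathfrak m$.
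Since $\Lambda(A/I)$ is a finite faithful $\ol S$-module, the ideals $\mathfrak n_i(A/I)$ are proper. Their preimages in $A$ are proper ideals that contain
$\mathfrak mA$ and have sum $A$. This contradicts the first paragraph.

So the finite morphism $\Spec\ol S\to\Spec S$ is injective on closed points. As $k$ is algebraically closed, it is a universal homeomorphism onto its
scheme-theoretic image. By \cite[Prop.\ 6.6]{Ko}, a power of the Frobenius morphism factors through any finite universal homeomorphism of schemes
of finite type over $k$. That is, for some power $q$ of $p$, all $q$th powers in $\ol S$ lie in the image of $S$.
\end{proof}

\begin{lemma}\label{glue}
Let $A\subset\wt A$ be commutative algebras with a common ideal $J$, and assume that $\wt A$ is a finitely generated $A$-module. If $\wt A$ and $A/J$ have
property {\rm (N)}, then so does $A$.
\end{lemma}

\begin{proof}
Let $z\in(A/J)\inv$. By Lemma \ref{lift}, a power of $z$ lifts to $\wt A\inv$. The lift lies in $A\inv$, because $A$ is the preimage of $A/J$ in $\wt A$.
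So $(A/J)\inv$ is integral over $A\inv$. Next, $\wt A/J$ is a finitely generated $A/J$-module, so it is finite over $(A/J)\inv$.
Hence $(\wt A/J)\inv$ is also integral over $A\inv$.

For $s\in\wt A\inv$ there is therefore a monic polynomial $f$ of positive degree over $A\inv$ with $f(s)\in\Hom(\one,J)\subset A\inv$.
Thus $s$ is integral over $A\inv$. As $\wt A\inv$ is finitely generated, it is finite over a finitely generated subalgebra $S$ of $A\inv$.
Then $\wt A$ is finite over $S$, and hence so is its $S$-submodule $A$.
\end{proof}

If $\B$ is semisimple, these three lemmas hold in any characteristic, since $\Hom(\one,-)$ is exact and all invariants lift.

\begin{thm}\label{noether}
Let $\B$ be a finite braided tensor category. The following are equivalent.
\begin{enumerate}
\item[(i)] For every finitely generated commutative algebra $A$, the algebra $A\inv$ is finitely generated and $A$ is finite over $A\inv$.
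\item[(ii)] The characteristic of $k$ is positive or $\B$ is semisimple.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (ii). By Theorem \ref{hilbert} we may suppose that $A\neq 0$ and that all proper quotients of $A$ have property (N). There are three cases.

Suppose $A$ has a nonzero ideal $I$ with $I^2=0$. By Lemma \ref{squarezero}, $A/I$ is finite over a finitely generated subalgebra $S$ of $A\inv$.
By Theorem \ref{hilbert}, $I$ is a finitely generated $A/I$-module. So $I$, and therefore $A$, is finite over $S$.

Suppose there is no such ideal, but $IJ=0$ for some nonzero ideals $I,J$. Then $I\cap J$ has square zero, so it is zero. Thus $A$ embeds in
$\wt A=A/I\times A/J$, and $I+J$ is a common ideal. Lemma \ref{glue} applies.

Finally suppose $A$ is prime. Take $\wt A$ and a nonzero common ideal $J$ as in Theorem \ref{prime}(b), so that $\wt A$ has property (N). By Theorem \ref{prime}(a),
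$J$ contains a nonzero invariant $z$, which acts on $\ol A$ as a nonzero scalar. So $\wt A$ is isomorphic as an $A$-module to the ideal $z\wt A$ of $A$.
This is finitely generated by Theorem \ref{hilbert}, and Lemma \ref{glue} applies again. This proves (i).

Conversely, assume that $k$ has characteristic 0 and $\B$ is not semisimple. Then $\one$ is not projective, so there is an extension
$0\to L\to X\to\one\to 0$ with $L$ simple and class $\delta\neq 0$. We have $L\not\simeq\one$, because $\Ext^1(\one,\one)=0$ in characteristic 0
\cite[Thm.\ 4.4.1]{EGNO}. Let $J$ be the ideal of $T(X)$ generated by $L$. As in the proof of Lemma \ref{squarezero}, the degree $n$ part of $T(X)/J^2$ is an extension of
$\one$ by $L^{\oplus n}$ with class $(\delta,\dots,\delta)$. The kernels of the sum maps $L^{\oplus n}\to L$ form an ideal. Let $A$ be the quotient of $T(X)/J^2$ by this ideal.
For $n\geq 1$, its component $A_n$ is an extension of $\one$ by $L$ with class $n\delta$.

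For $a,b\geq 1$, the morphism $mc-m\colon A_a\ot A_b\to A_{a+b}$ vanishes on $L\ot A_b$ and on $A_a\ot L$, by naturality of $c$. It takes values in $L$. So it factors
through a morphism $\one\to L$, and is zero. Thus $A$ is commutative and finitely generated. Since $n\delta\neq 0$, we have $\Hom(\one,A_n)=0$ for all $n\geq 1$.
So $A\inv=k$, while $A$ is not finite.
\end{proof}

\begin{remark}
The failure of integrality over invariants in characteristic 0 was observed by Zhu \cite{Z} for Sweedler's Hopf algebra. Theorem \ref{noether} and Lemma \ref{lift} show
that in positive characteristic, invariants lift up to a power along every surjection of finitely generated commutative algebras. This is the braided
form of the geometric reductivity considered in \cite{CEO,Co}.
\end{remark}

\section{Cohomology of braided Hopf algebras}\label{sec-strands}

Let $K$ be a finite dimensional Hopf algebra and let $R$ be a Hopf algebra in $\YD$. Let $A$ be the algebra $\coh^*(R,k)=\Ext^*_R(k,k)$ with the opposite of
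the usual cup product. By \cite[Cor.\ 3.13]{MPSW}, $A$ is a braided graded commutative algebra in $\YD$. The action on cochains may be defined using the
antipode or its inverse. The two choices differ by the double dual functor, a braided autoequivalence, so commutativity holds for both.

We say that a finite dimensional augmented algebra $R$ has {\em finitely generated cohomology} if $\coh^*(R,k)$ is a finitely generated algebra and
$\coh^*(R,M)$ is a finitely generated module over it for every finite dimensional $M$. For the braided Hopf algebras that arise from the coradical
filtration, the second condition follows from the first.

\begin{cor}\label{local}
Suppose that $R$ is finite dimensional with nilpotent augmentation ideal, and that the algebra $\coh^*(R,k)$ is finitely generated. Then $R$ has finitely generated cohomology.
\end{cor}

\begin{proof}
The ring $\coh^*(R,k)$ is Noetherian by Corollary \ref{plain}. All composition factors of $M$ are trivial, so the statement follows from the long exact sequence by induction on $\dim M$.
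\end{proof}

Now let $R=\bigoplus_{n\geq 0}R_n$ be a graded Hopf algebra in $\YD$, with $R_0=k$ and each $R_n$ finite dimensional. We do not assume that $R$ is finite dimensional.
Write $A^{i,n}$ for the part of $A$ of cohomological degree $i$ and weight $n$, where the weight comes from the grading of $R$. It vanishes unless $n\geq i$.
The {\em linear strands} of the cohomology are
$$
  A_{(j)}=\bigoplus_n A^{n-j,n}\qquad(j\geq 0).
$$
The strand $A_{(0)}$ is a subalgebra, called the diagonal, and each $A_{(j)}$ is a bimodule over it.

\begin{thm}\label{strands}
The algebra $A_{(0)}$ is finitely generated and Noetherian, and each $A_{(j)}$ is a finitely generated left $A_{(0)}$-module. For each $j$, the dimension of
$A^{n-j,n}$ is a quasi-polynomial in $n$ for large $n$.
\end{thm}

\begin{proof}
The reduced bar cochains of finite weight form a differential graded algebra $C=T(V)$, where $V=\bigoplus_{a\geq 0}V_a$ and $V_a$ is dual to $R_{a+1}$.
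Grade $C$ by weight minus cohomological degree. Then $V_a$ has degree $a$, the differential has degree $-1$, and $\coh_j(C)=A_{(j)}$.
In particular $A_{(0)}$ is a quotient of $C_0=T(V_0)$. It is Noetherian by Corollary \ref{plain}.

Let $j\geq 1$, and assume that $A_{(i)}$ is finitely generated for $i<j$. The augmentation ideal $C^+=C\ot V$ is filtered by the subcomplexes of left $C$-modules
$G_a=C\ot(V_0\oplus\cdots\oplus V_a)$. The quotient $G_a/G_{a-1}$ has homology $A_{(j-a)}\ot V_a$ in degree $j$. So $\coh_j(C^+/G_0)$ has a finite filtration whose
layers are subquotients of the modules $A_{(j-a)}\ot V_a$ with $1\leq a\leq j$. It is therefore a Noetherian left $C_0$-module. The exact sequence
$$
  A_{(j)}\ot V_0\longrightarrow A_{(j)}\longrightarrow\coh_j(C^+/G_0)
$$
shows that $A_{(j)}/A_{(j)}A^{1,1}$ is a finitely generated left $A_{(0)}$-module. By braided commutativity, $A_{(j)}A^{1,1}=A^{1,1}A_{(j)}$. So $A_{(j)}$ is finitely
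generated, by the graded Nakayama lemma. The last statement follows from Corollary \ref{series}, whose proof works equally well with dimension in place of length.
\end{proof}

\begin{cor}\label{braid}
Let $V$ be a finite dimensional Yetter-Drinfeld module over a finite dimensional Hopf algebra, and let the braid group $B_n$ act on $V^{\ot n}$ through the braiding.
For each $j$, the dimension of $\coh_j(B_n,V^{\ot n})$ is a quasi-polynomial in $n$ for large $n$.
\end{cor}

\begin{proof}
Let $U$ be the dual of the braided vector space $V$, with its braiding multiplied by $-1$. It is again a Yetter-Drinfeld module over a finite dimensional Hopf
algebra. Its quantum shuffle algebra $R$ is a connected graded Hopf algebra in that category. Ellenberg, Tran and Westerland \cite{ETW} proved that
$\coh_j(B_n,V^{\ot n})\simeq\Ext_R^{n-j,n}(k,k)$. Now apply Theorem \ref{strands}.
\end{proof}

When $V$ is spanned by a union of conjugacy classes in a finite group, these groups are the homology groups of Hurwitz spaces, and quasi-polynomial growth is
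proved in \cite{BM}. The corollary also applies, for example, to every finite dimensional module over a quasitriangular small quantum group or over the double of a finite group scheme.

\section{Radford biproducts}\label{sec-biproducts}

For a finite tensor category $\C$ and an ind-object $N$, write $\coh^*(\C,N)=\Ext^*(\one,N)$. We say that $\C$ has finitely generated cohomology if
$\coh^*(\C,\one)$ is a finitely generated algebra and $\coh^*(\C,N)$ is a finitely generated module over it for each finite $N$.

\begin{lemma}\label{coefficients}
Let $\C$ have finitely generated cohomology. Let $S$ be a finitely generated commutative $k$-algebra, and let $N$ be an ind-object of $\C$ that is finite over $S$.
Then $\coh^*(\C,N)$ is a finitely generated module over the Noetherian ring $S\ot\coh^*(\C,\one)$.
\end{lemma}

\begin{proof}
The radical filtration of $N$ is finite and is stable under $S$. Each layer is a finite sum of objects $M\ot L$, where $L$ is simple and $M$ is a finitely generated
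$S$-module. We have $\coh^*(\C,M\ot L)=M\ot\coh^*(\C,L)$, and the long exact sequence finishes the proof.
\end{proof}

The Drinfeld center $\mathcal Z(\C)$ is a finite braided tensor category \cite{EO}. So Theorem \ref{noether} has the following consequence.

\begin{thm}\label{cfg}
Let $k$ have positive characteristic, and let $\C$ be a finite tensor category with finitely generated cohomology. Let $A$ be a finitely generated commutative algebra in
$\mathcal Z(\C)$, and let $N$ be a finitely generated $A$-module in $\C$. Then $\coh^*(\C,A)$ is a finitely generated Noetherian algebra, and $\coh^*(\C,N)$ is a
finitely generated module over it.
\end{thm}

\begin{proof}
Let $S$ be the algebra of invariants of $A$ in $\mathcal Z(\C)$. By Theorem \ref{noether}, $S$ is finitely generated, and $A$ and $N$ are finite over $S$. By Lemma
\ref{coefficients}, $\coh^*(\C,A)$ and $\coh^*(\C,N)$ are finite over $S\ot\coh^*(\C,\one)$. This ring acts on both through its natural homomorphism to $\coh^*(\C,A)$.
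\end{proof}

We return to the notation of Section \ref{sec-strands}, now with $R$ finite dimensional. For an $R\# K$-module $M$, the cohomology $\coh^*(R\# K,M)$ is the
hypercohomology of $K$ with coefficients in the bar cochains of $R$ with values in $M$. This gives the Lyndon-Hochschild-Serre spectral sequence
\begin{equation}\label{lhs}
  E_2^{s,t}(M)=\coh^s(K,\coh^t(R,M))\Longrightarrow\coh^{s+t}(R\# K,M).
\end{equation}
It is multiplicative for $M=k$, and in general it is a module over the spectral sequence for $k$. The row $E_2^{*,0}(k)=\coh^*(K,k)$ consists of permanent cycles.

Suppose that $R\neq k$ is connected graded and that $A$ is finitely generated. Let $\nu$ be the largest value of $n/i$ with $i>0$ and $A^{i,n}\neq 0$. It is attained
on a generator. Let
$$
  A_\nu=\bigoplus_{n=\nu i}A^{i,n}.
$$
This is a subalgebra of $A$ in $\YD$. It is also a quotient algebra of $A$, so it is finitely generated. We call $R$ {\em pure} if it is connected graded, $A$ is finitely generated, and $A$ is a
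finitely generated $A_\nu$-module. A pure algebra has finitely generated cohomology, by Corollary \ref{local}.

\begin{thm}\label{biproduct}
Let $K$ be a finite dimensional Hopf algebra and let $R$ be a finite dimensional Hopf algebra in $\YD$. Assume that both have finitely generated cohomology.

{\rm (a)} If $K$ is semisimple, then $R\# K$ has finitely generated cohomology.

{\rm (b)} If $k$ has positive characteristic, then the algebra $E_2(k)$ in {\rm (\ref{lhs})} is finitely generated and Noetherian, and $E_2(M)$ is a finitely generated
module over it for every finite dimensional $M$. In particular $\dim\coh^n(R\# K,M)$ is bounded by a polynomial in $n$.

{\rm (c)} If $k$ has positive characteristic and $R$ is pure, then $R\# K$ has finitely generated cohomology.
\end{thm}

\begin{proof}
In characteristic 0, the double of a semisimple Hopf algebra is semisimple \cite[\S9.3]{EGNO}. So Theorem \ref{noether} applies to $A$ in all three cases. The graded algebra
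$S=A\inv$ is finitely generated, and $A$ is finite over $S$. Hence $\coh^*(R,M)$ is finite over $S$, which acts on it by $K$-linear maps. By Lemma \ref{coefficients},
$E_2(M)$ is a finitely generated module over $S\ot\coh^*(K,k)$. This proves (b). If $K$ is semisimple, then $\coh^*(K,k)=k$ and $E_2(M)=\coh^*(R\# K,M)$, which proves (a).

For (c), apply Theorem \ref{noether} to $A_\nu$. The algebra $S_\nu=A_\nu\inv$ is finitely generated, and $A_\nu$ is finite over it. By purity, $\coh^*(R,M)$ is finite over
$S_\nu$. So $E_2(M)$ is a finitely generated module over $S_\nu\ot\coh^*(K,k)$.

Give $K$ weight zero. The differentials in the spectral sequence for $k$ then preserve weight. If $z\in S_\nu$ has cohomological degree $t$ and $r\geq 2$, then $d_r(z)$
lies in a subquotient of $\coh^r(K,A^{t-r+1,\nu t})$. This group is zero by the definition of $\nu$. So $S_\nu$ consists of permanent cycles.
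Apply Lemma \ref{ss} to the subalgebra generated by the even parts of $S_\nu$ and $\coh^*(K,k)$.
\end{proof}

The same classes survive, after taking powers, in filtered deformations.

\begin{cor}\label{lifting}
Let $k$ have characteristic $p>0$. Let $H$ be a finite dimensional Hopf algebra whose coradical is a semisimple Hopf subalgebra $K$, so that $\gr H\simeq R\# K$
for the coradical filtration. If $R$ is pure, then $H$ has finitely generated cohomology.
\end{cor}

\begin{proof}
Place a finite dimensional $H$-module $M$ in filtration degree zero. Consider the spectral sequence of the filtered bar complex,
$$
  E_1(M)=\coh^*(R\# K,\gr M)\Longrightarrow\coh^*(H,M).
$$
By the proof of Theorem \ref{biproduct}(c), $E_1(M)$ is finite over $S_\nu$. The differential $d_r$ raises cohomological degree by 1 and weight by $r$. So for $r>\nu$ it
vanishes on all classes of $E_r(k)$ whose weight is $\nu$ times their degree. Each $d_r$ is a derivation of a graded commutative algebra, and so vanishes on $p$th powers of even classes.
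Therefore, if $a\geq\nu$, the $p^a$th power of each homogeneous even element of $S_\nu$ is a permanent cycle. The algebra $S_\nu$ is finite over the subalgebra generated by finitely
many such powers, and Lemma \ref{ss} applies.
\end{proof}

\begin{example}
If $R$ is Koszul, then $A=A_{(0)}$ and $R$ is pure with $\nu=1$.

Suppose instead that, as a graded algebra, $R$ is generated by elements $x_1,\dots,x_\theta$ of degree 1 with relations $x_ix_j=q_{ij}x_jx_i$ $(i<j)$ and $x_i^N=0$.
By \cite[\S4]{MPSW}, $A$ is finite over the subalgebra generated by classes $\xi_1,\dots,\xi_\theta$ of cohomological degree 2 and weight $N$, and its other generators have
degree 1 and weight 1. So $R$ is pure with $\nu=N/2$.

In positive characteristic, Theorem \ref{biproduct}(c) applies in both cases to every realization of $R$ as a graded Hopf algebra in $\YD$, where $K$ is any finite dimensional Hopf algebra
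with finitely generated cohomology. The action of $K$ need not be diagonal or lift to a deformation of $R$. Since $R\# K$ may then take the place of $K$, the construction can be iterated.
\end{example}

\end{document}
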